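\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\KK}{\mathbb K}\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}\newcommand{\BB}{\mathbb B}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}
\newcommand{\fd}{\mathfrak d}\newcommand{\be}{\mathbf e}
\newcommand{\wt}{\widetilde}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
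\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\ord}{ord}

\title[Bogomolov property for adelic lines]{Bogomolov property for adelic lines in Galois representations of weight two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weil height, Bogomolov property, isogenies, Galois representations, Heisenberg group}
\subjclass[2020]{11G50; 11F80}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over an arbitrary number field. We prove that the fields of definition of the cyclic subgroups of $E$, of all orders, contain altogether only finitely many numbers of Weil height less than $c$, where $c>0$ is an absolute constant. The same holds for lines in a general family of two-dimensional Galois representations of weight two with big image. No supersingular or supercuspidal prime is needed, and no Frobenius element is used. The proof turns a small point into an almost integral operator on a representation of a finite Heisenberg group, and estimates the rank of this operator in two incompatible ways.
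\end{abstract}

\maketitle

\section*{Introduction}

Write $h$ for the absolute logarithmic Weil height. Following Bombieri and Zannier \cite{BZ}, a set of algebraic numbers has the \emph{Bogomolov property} (B) if the non-zero values of $h$ on it stay away from $0$. Abelian extensions of number fields have (B) \cite{AD,AZ}, and Habegger \cite{Ha} proved it for $\QQ(E_{\rm tors})$ when $E$ is an elliptic curve over $\QQ$. One expects the same for the adelic Galois representation of any abelian variety or eigenform.

For a representation with values in $\GL_d(\ZZ_p)$, Conti and Terracini \cite{CT} obtained (B) in considerable generality from ramification at $p$ alone, by means of Sen's theorem. They single out the restriction to one prime as the main limitation of their method, and raise the question of how the lower bound depends on $p$. To handle infinitely many primes at once, the known arguments require a place at which a power of Frobenius is central, as in \cite{ADZ}. For elliptic curves this is a supersingular place. Elkies \cite{El} provides such places when the base field has a real embedding (see \cite{Sa} for the application), but over a totally imaginary field not even one is known to exist in general. For eigenforms one assumes that $a_p=0$ for some $p$ \cite{AT,Pi}, or that some local component is supercuspidal \cite{CPT}. The recent results on fields of bounded root discriminant \cite{JT} do not apply either, since the root discriminants at hand are unbounded.

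We prove a height gap that involves all primes and needs no auxiliary place. For a cyclic subgroup $C$ of an elliptic curve over $\KK$, let $\KK(C)$ be its field of definition.

\begin{introthm}[Corollary \ref{cor:ell}]\label{A}
There is an absolute constant $c>0$ with the following property. For every number field $\KK$ and every elliptic curve $E/\KK$ without complex multiplication, the set
\[
\bigcup_{C\subset E\ \mathrm{cyclic}}\{\alpha\in\KK(C)\ |\ h(\alpha)<c\}
\]
is finite. In particular, the union of the fields $\KK(j(E'))$, for $E'$ isogenous to $E$ over $\overline\QQ$, has property \textup{(B)}.
\end{introthm}

To our knowledge, property (B) is new here for totally imaginary $\KK$, and the independence of $c$ from $E$ is new even over $\QQ$. Theorem \ref{A} is a special case of Theorem \ref{thm:main}, on families of Galois representations. That theorem also applies to every newform of weight two without complex multiplication, at the primes of degree one of its Hecke field (Corollary \ref{cor:mod}).

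The core of the proof is a statement at one prime, which is uniform in the prime and in the base field. Given a continuous $\rho:G_\KK\to\GL_2(\ZZ_\ell)$ and $x\in\PP^1(\ZZ_\ell)$, let $\KK(x,\ell^n)$ be the field fixed by the stabilizer of $x$ modulo $\ell^n$. We say that $\rho$ satisfies (BT) if $\ell$ is unramified in $\KK$ and, at every place $v\mid\ell$, the local representation is the Tate module of an $\ell$-divisible group of dimension one over $\cO_v$.

\begin{introthm}[Theorem \ref{thm:prime}]\label{B}
There are absolute constants $c>0$ and $\ell_0$ such that, if $\ell\ge\ell_0$, $\rho$ satisfies \textup{(BT)} and $\rho(G_\KK)\supseteq\SL_2(\ZZ_\ell)$, then $h(\alpha)\ge c$ for all $x$, all $n$ and all $\alpha\in\KK(x,\ell^n)\setminus\KK$.
\end{introthm}

Nothing is assumed on the degree of $\KK$ or on the ramification away from $\ell$. The local hypothesis alone would not suffice: the Kummer representation attached to $2$ satisfies (BT) for odd $\ell$, and one of its lines has field $\QQ(2^{1/\ell})$. The usual metric inequalities lose a power of $\ell$, so we replace them with the following steps.
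\begin{itemize}
\item[(1)] The product formula prevents an almost integral matrix from having many small non-zero singular values. Its rank is therefore bounded by its Hilbert--Schmidt norm (Section \ref{sec:matrices}).
\item[(2)] For $n\ge2$, the layer $\KK(x,\ell^n)/\KK(x,\ell^{n-1})$ becomes a Kummer extension with almost maximal different. By (1), its small points are radicals (Section \ref{sec:kummer}), and the big image excludes these.
\item[(3)] The first layer, whose Galois closure is not solvable, is the main difficulty (Section \ref{sec:first}). From a small point we build an almost integral operator $X$ of small norm on the Schr\"odinger representation of the Heisenberg group of $\FF_\ell^2$. We then compress the Heisenberg operators by $X$. By (1), a typical compression has small rank, whereas a fourth moment identity shows that some have larger rank. This is impossible, because the Galois group permutes them transitively.
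\end{itemize}
The principle in (1) is familiar from L\"uck's approximation theorem \cite{Lu}. Deducing semistability from a Heisenberg action is an idea of Bost \cite{Bo}. Moment identities like the one in (3) occur in the theory of stabilizer states \cite{GNW}.

We do not prove (B) for the whole of $\KK(E_{\rm tors})$, and that problem remains open. The fields $\KK(C)$ generate the field cut out by the projective adelic representation, but we control their union, not their compositum. The first layer also uses the weight two hypothesis in an essential way. Finally, we have not computed $c$.

\subsection*{Notation}
Blackboard letters $\KK,\LL,\MM,\BB$ denote algebraic extensions of $\QQ$. For a place $w$ of a number field $\MM$, the absolute value $|\cdot|_w$ extends a standard one of $\QQ$, and $n_w=[\MM_w:\QQ_w]/[\MM:\QQ]$. For each $w\mid\infty$ we fix an embedding in $\CC$, and we put $\Av f=\sum_{w\mid\infty}n_wf(w)$. The $\ell$-adic valuation satisfies $\ord\ell=1$, and $\fd(\cdot/\cdot)$ is the valuation of a local different. We write $\Gamma(\ell^s)=\ker(\SL_2(\ZZ_\ell)\to\SL_2(\ZZ/\ell^s))$.

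A complex $d\times d$ matrix $A$ has singular values $s_1(A)\ge\dots\ge s_d(A)$, and is a \emph{contraction} if $s_1(A)\le1$. We put $\tr=\frac1d\Tr$ and $\|A\|_p^p=\frac1d\sum_js_j(A)^p$.

We argue by contradiction along sequences of counterexamples, whose index we omit; $o(\cdot)$ refers to such a sequence. An estimate valid along every sequence is automatically uniform in auxiliary choices. We use Bilu's theorem \cite{Bi} in this form: if $h(\beta)\to0$ and $\deg\beta\to\infty$, then for each integer $n\ne0$ the mean of $(z/|z|)^n$ over the complex conjugates $z$ of $\beta$ tends to $0$.

\section{A consequence of the product formula}\label{sec:matrices}

Let $\MM$ be a number field. An \emph{adelic structure} on $\MM^d$ consists of a lattice $\Lambda_w\subset\MM_w^d$ for each finite $w$, equal to $\cO_w^d$ for almost all $w$, and of the standard hermitian norm at the infinite places. This defines a hermitian vector bundle. It is \emph{semistable} if no non-zero subspace has larger slope than $\MM^d$; see \cite[Appendix]{Bo}.

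\begin{lemma}\label{lem:ss}
Suppose that some set of matrices acts irreducibly on $\MM^d$ and isometrically at every place. Then the adelic structure is semistable, and every matrix $Y$ of rank $r$ satisfies $\sum_wn_w\log\|{\wedge^r}Y\|_w\ge0$.
\end{lemma}

\begin{proof}
The largest subspace of maximal slope is unique, hence invariant, hence equal to $\MM^d$. The sum equals $\widehat\deg(\MM^d/\ker Y)-\widehat\deg(\operatorname{im}Y)$. By semistability the quotient has slope at least that of $\MM^d$, and the image has slope at most that of $\MM^d$.
\end{proof}

Signed permutation matrices show that the standard structure is semistable. For a matrix $Y$ we set
\[ h_w(Y)=\max_{0\le r\le d}\log\|{\wedge^r}Y\|_w\ge0, \]
so that $h_w(YY')\le h_w(Y)+h_w(Y')$. For lattices $\Lambda'=g\Lambda\subseteq\Lambda$ we put $\ind(\Lambda:\Lambda')=-\log|\det g|_w$, a fixed multiple of the length of $\Lambda/\Lambda'$.

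Our matrices will have the form $\cT(a)=B_2\diag(a)B_1$, where $a=(a_x)_{x\in\Omega}$ is a vector and $B_1,B_2$ are fixed rectangular matrices. The next lemma bounds their denominators.

\begin{lemma}\label{lem:den}
Let $w$ be finite, $\cR$ a subring of $\cO_w^\Omega$, and $\Lambda'\subseteq\Lambda_w$ a lattice with $\cT(\cR)\Lambda'\subseteq\Lambda_w$. If $a,b\in\cR$ and no $b_x$ vanishes, then
\[ h_w(\cT(a/b))\le\ind(\Lambda_w:\Lambda')-\sum_x\log|b_x|_w. \]
\end{lemma}

\begin{proof}
Let $\mathcal L\subset\MM_w^\Omega$ be the lattice generated by $\cR\cdot B_1\Lambda'$ and a sufficiently small multiple of $\cO_w^\Omega$. It is stable under $\cR$, and $B_2\mathcal L\subseteq\Lambda_w$. Put $\Lambda''=\Lambda'\cap B_1^{-1}(b\mathcal L)=g\Lambda_w$. Since $\Lambda'/\Lambda''$ embeds in $\mathcal L/b\mathcal L$, the number $h_w(g^{-1})=\ind(\Lambda_w:\Lambda'')$ is at most the claimed bound. Moreover $\cT(a/b)\Lambda''\subseteq\Lambda_w$, that is, $h_w(\cT(a/b)g)=0$.
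\end{proof}

We turn to the infinite places. Let $0<\eps\le1$. For a complex matrix $A$ and a contraction $\wt A$, write $A\approx_\eps\wt A$ if $A-\wt A$ is the sum of a matrix of rank at most $\eps d$ and one of operator norm at most $\eps$. If also $B\approx_\eps\wt B$, then $AB\approx_{3\eps}\wt A\wt B$. With $m=\lfloor\eps d\rfloor$, Weyl's inequalities give $s_{j+m}(A)\le s_j(\wt A)+\eps$, and the same with $A,\wt A$ exchanged. Summing over $j$ gives
\begin{equation}\label{eq:weyl}
\frac1d\sum_j\bigl|\min\{1,s_j(A)\}-s_j(\wt A)\bigr|\le4\eps .
\end{equation}
In particular, if $A$ has rank $r$, then
\begin{equation}\label{eq:tail}
\frac1d\sum_{j>r}s_j(\wt A)\le4\eps,\qquad
\|\wt A\|_2^2\le\frac rd+4\eps,\qquad
\|\wt A\|_2^4\le\frac rd\,\|\wt A\|_4^4+8\eps,
\end{equation}
the last inequality by Cauchy--Schwarz.

Now let $\MM$, $d$ and $Y\in\mathrm M_d(\MM)$ vary in a sequence. A \emph{model} of $Y$ is a family $\wt Y$ of contractions, one for each $w\mid\infty$, such that $Y\approx_{o(1)}\wt Y$ on a set of infinite places of total weight $1-o(1)$. A product of boundedly many models is a model of the product.

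Here is the basic example. Suppose that $|\Omega|\le2d$ and that, at each infinite place, $\cT(a)=\iota^*\diag(a)\,\iota$ with $\iota$ of norm at most $1$. Let $a_x\in\MM^\times$ satisfy $\max_xh(a_x)=o(1)$. Since $\Av\bigl|\log|a_x|_w\bigr|\le2h(a_x)$, Markov's inequality shows that
\begin{equation}\label{eq:model}
\cT(a/|a|)\text{ is a model of }\cT(a),\qquad\text{and}\qquad \Av h_w(\cT(a))\le\sum_xh(a_x)=o(d).
\end{equation}

\begin{proposition}\label{prop:rank}
Let the adelic structures be as in Lemma \ref{lem:ss}, and fix $\kappa\ge1$. Suppose that $Y$ has rank $r$ and a model $\wt Y$, and that
\[ \Av h_w(Y)=o(d),\qquad \sum_{w\nmid\infty}n_w\log\|{\wedge^r}Y\|_w\le r\log\kappa+o(d). \]
Then $r/d\le\kappa^2\Av\|\wt Y\|_2^2+o(1)$.
\end{proposition}

\begin{proof}
At $w\mid\infty$ put $t_j=\min\{1,s_j(Y)\}$. From $\log(\kappa t)\le\frac12(\kappa^2t^2-1)$ we get
\[ \log\|{\wedge^r}Y\|_w= h_w(Y)+\sum_{j\le r}\log t_j\le h_w(Y)-r\log\kappa+\frac12\Bigl(\kappa^2\sum_jt_j^2-r\Bigr). \]
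By \eqref{eq:weyl}, $\Av\sum_jt_j^2=d\Av\|\wt Y\|_2^2+o(d)$. Now sum over all places and apply Lemma \ref{lem:ss}.
\end{proof}

\section{Small points in Kummer extensions with large different}\label{sec:kummer}

Let $q=\ell^k$ be a prime power, and let $\MM/\MM_0$ be a cyclic extension of number fields of degree $q$, with $\mu_q\subset\MM_0$. Let $\tau$ generate its Galois group. For a place $w\mid\ell$ of $\MM$, let $e_w$ be the absolute ramification index of $\MM_{0,w}$. We define the \emph{defect} of the extension by
\begin{equation}\label{eq:defect}
\begin{gathered}
\Delta(\MM/\MM_0)=\log\ell\,\sum_{w\mid\ell}n_w\Delta_w,\\
\Delta_w=\max\Bigl\{0,\ k+\frac1{e_w}-\fd(\MM_w/\MM_{0,w})\Bigr\}.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:kummer}
There is an absolute constant $c_1>0$ such that every $\alpha\in\MM^\times$ with $h(\alpha)+\Delta(\MM/\MM_0)<c_1$ satisfies $\tau\alpha/\alpha\in\mu_q$.
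\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $h(\alpha)+\Delta(\MM/\MM_0)=o(1)$. Take $\Omega=\ZZ/q$ and $d=q$, fix a generator $\zeta$ of $\mu_q$, and identify $a\in\MM$ with the vector $(a_x)=(\tau^xa)$. For any vector $a$ put
\[ \hat a(i)=\frac1q\sum_x\zeta^{-ix}a_x,\qquad \cT(a)=\bigl(\hat a(i-j)\bigr)_{i,j}. \]
Thus $\cT(a)$ is the conjugate of $\diag(a)$ by the Fourier matrix, and \eqref{eq:model} applies. We use the standard adelic structure.

\emph{Finite places.} Let $w\mid\ell$, let $D$ be its decomposition group and $\chi$ a character of $D$. Choose $y\in\MM_w^\times$ with $ty=\chi(t)y$ for $t\in D$. For $z\in\cO_w$, the sum $\sum_{t\in D}\chi(t)\,tz=y^{-1}\Tr(yz)$ has valuation at least $\fd(\MM_w/\MM_{0,w})-1/e_w$, by the definition of the different. Let $\cR$ be the ring of those $a\in\MM$ for which all $a_x$ lie in $\cO_w$. Splitting $\hat a(i)$ along the cosets of $D$, we find $\ord\hat a(i)\ge-\Delta_w$ for $a\in\cR$. Since $\cR$ is a principal ideal domain, $\alpha=a/b$ with $a,b\in\cR$ coprime. Lemma \ref{lem:den}, with $\Lambda'$ a multiple of $\cO_w^q$, gives
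\[ h_w(\cT(\alpha))\le q\Delta_w\log\ell+\sum_x\log^+|\alpha_x|_w. \]
At the other finite places this holds without the first term. Hence $\sum_{w\nmid\infty}n_wh_w(\cT(\alpha))=o(q)$.

\emph{Submatrices.} At an infinite place put $u_x=\alpha_x/|\alpha_x|$, so that $U=\cT(u)$ is unitary. For $I,J\subseteq\ZZ/q$ let $P_I,P_J$ be the coordinate projections. Proposition \ref{prop:rank} applies to $Y=P_I\cT(\alpha)P_J$ and $\wt Y=P_IUP_J$, with $\kappa=1$. If $r$ is the rank of $Y$ and $s_j=s_j(\wt Y)$, then
\[ 0\le\sum_js_j^2(1-s_j^2)\le r-\sum_js_j^2+2\sum_{j>r}s_j^2 . \]
By the proposition and \eqref{eq:tail}, it follows that $\Av(\|\wt Y\|_2^2-\|\wt Y\|_4^4)=o(1)$, uniformly in $I,J$. On the other hand, with $Q=UP_JU^*$,
\[ \|\wt Y\|_2^2-\|\wt Y\|_4^4=\frac1q\sum_{i\in I,\,j\notin I}|Q_{ij}|^2. \]
For $i\ne j$, the mean of $|Q_{ij}|^2$ over all $J$ is $\frac14\sum_m|U_{im}|^2|U_{jm}|^2$. So the mean of the right-hand side over all $I,J$ is $\frac1{16}(1-\sum_i|\hat u(i)|^4)$. We conclude that $\Av\max_i|\hat u(i)|\to1$.

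\emph{Conclusion.} By Parseval's formula, at most infinite places $u$ is close in mean square to a function $x\mapsto\gamma\zeta^{ix}$ with $|\gamma|=1$. Hence the mean of $z/|z|$ over the conjugates $z$ of $\beta=\alpha\cdot\tau^2\alpha/(\tau\alpha)^2$ tends to $1$. As $h(\beta)\to0$, Bilu's theorem shows that $\deg\beta$ is bounded. By Northcott's theorem $\beta$ takes finitely many values, so eventually it is a root of unity with positive conjugates: $\beta=1$. Then $\tau\alpha/\alpha$ lies in $\MM_0$ and has norm $1$, so it lies in $\mu_q$. This is a contradiction.
\end{proof}

\section{Small points in the field of a line modulo $\ell$}\label{sec:first}

\begin{theorem}\label{thm:first}
There are absolute constants $c_2>0$ and $\ell_2$ with the following property. If $\ell\ge\ell_2$, $\rho:G_\KK\to\GL_2(\ZZ_\ell)$ satisfies \textup{(BT)}, and its image modulo $\ell$ contains $\SL_2(\FF_\ell)$, then $h(\alpha)\ge c_2$ for every $\alpha\in\KK(x,\ell)\setminus\KK$.
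\end{theorem}

Throughout this section we consider a sequence of counterexamples with $\ell\to\infty$ and $h(\alpha)\to0$. Let $V=\FF_\ell^2$ be the residual representation and $\Omega$ the set of lines in $V$. Let $\zeta$ be a primitive $\ell$-th root of unity, $\MM=\KK(V,\zeta)$ and $d=\ell$. We identify an element $a$ of $\KK(x,\ell)$ with the vector $(a_y)_{y\in\Omega}$ of its conjugates, so that $\sigma a_y=a_{\sigma y}$ for $\sigma\in G_\KK$. Since $G_\KK$ is doubly transitive on $\Omega$ and $\alpha\notin\KK$, the $\alpha_y$ are distinct.

\subsection{The Heisenberg operators}
For $R=(r,s)\in V$, define an operator on functions $\theta:\FF_\ell\to\MM$ by
\[ (T_R\theta)(j)=\zeta^{s(2j+r)}\theta(j+r). \]
Then $T_RT_S=\psi(R,S)T_{R+S}$, where $\psi((r,s),(r',s'))=\zeta^{rs'-r's}$. At the infinite places the $T_R$ are unitary, and they form an orthonormal basis of $\mathrm M_\ell(\CC)$ for $\|\cdot\|_2$. For $y\in\Omega$, the operator $\Pi_y=\frac1\ell\sum_{R\in y}T_R$ is a projection of rank one, orthogonal at infinity. Explicitly, the line $\{(r,-tr)\}$ gives the matrix $\frac1\ell(\zeta^{t(i^2-j^2)})_{i,j}$, and the remaining line gives the projection on the basis vector $\be_0$. For a vector $a=(a_y)$ we put
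\[ \cT(a)=\frac12\sum_{y\in\Omega}a_y\Pi_y . \]
Since the $\Pi_y$ have rank one, $\cT$ has the form considered in Section \ref{sec:matrices}. The explicit matrices show that $\cT(1)$ is the projection on the even functions.

At an infinite place, choose unit vectors $\theta_y$ in the images of the $\Pi_y$, and set $\iota\theta=(\langle\theta,\theta_y\rangle/\sqrt2)_y$. Then $\cT(a)=\iota^*\diag(a)\,\iota$, and $\iota$ has norm $1$. As $\Tr(\Pi_y\Pi_z)=1/\ell$ for $y\ne z$,
\begin{equation}\label{eq:paley}
\iota\iota^*=\tfrac12(1+H),\qquad H_{yy}=0,\qquad |H_{yz}|=\ell^{-1/2}\quad(y\ne z).
\end{equation}
Up to normalization, $H$ is Paley's conference matrix.

\subsection{Integrality}
Despite the denominator $2\ell$, the operators $\cT(a)$ are almost integral. This is where (BT) enters.

\begin{lemma}\label{lem:int}
There are lattices $2\Lambda_w\subseteq\Lambda_w^+\subseteq\Lambda_w$, standard for almost all finite $w$, such that every $T_R$ preserves $\Lambda_w$ and, for each fixed $n\in\ZZ$,
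\[ \sum_{w\nmid\infty}n_wh_w^+(\cT(\alpha^n))=o(\ell). \]
Here $h_w^+$ is computed with respect to $\Lambda_w^+$.
\end{lemma}

\begin{proof}
Suppose that $w\nmid\ell$. Take $\Lambda_w=\cO_w^\ell$, and let $\Lambda_w^+$ be spanned by $\be_0$ and the $\be_j\pm\be_{-j}$, $j\ne0$. For $a\in\cO_w^\Omega$, the explicit matrices show that $\cT(a)$ kills $\be_j-\be_{-j}$, and maps $\be_j+\be_{-j}$ and $2\be_0$ to integral even functions. These lie in $\Lambda_w^+$. By Lemma \ref{lem:den},
\[ h_w^+(\cT(\alpha^n))\le-\log|2|_w+\sum_y\log^+|\alpha_y^n|_w. \]

Suppose that $w\mid\ell$. Let $W=W(\overline\FF_\ell)$, and let $\cO$ be the ring of integers of the completed maximal unramified extension of $\MM_w$. By (BT), $V$ is the group of points of the $\ell$-torsion $\cV$ of an $\ell$-divisible group over $W$. Call a function on $V$ \emph{regular} if it comes from $\cO(\cV)\otimes_W\cO$. Inertia acts on $\det V$ by the cyclotomic character, so $\psi$ is equivariant for inertia. By Raynaud's full faithfulness theorem \cite[Corollaire 3.3.6]{Ra}, $\psi$ extends to a morphism $\cV\times\cV\to\mu_\ell$.

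Put $\Op(f)=\frac1\ell\sum_Rf(R)T_R$. Then $\Op(f)\Op(g)=\Op(f*g)$, where
\[ (f*g)(S)=\frac1\ell\sum_Rf(R)\,g(S-R)\,\psi(R,S). \]
If $f,g$ are regular, the summand is regular on $\cV\times\cV$, so $f*g$ is regular by Lemma \ref{lem:flat}(iii). Hence $\mathcal A=\{\Op(f)\ |\ f\text{ regular}\}$ is a lattice in the matrix algebra which is closed under products. It is also closed under left multiplication by $T_S$, because $R\mapsto\psi(S,R)f(R-S)$ is regular along with $f$. Let $\Lambda_w=\Lambda_w^+$ be the intersection of $\MM_w^\ell$ with the module generated by $\mathcal A\cdot\cO^\ell$. It is preserved by the $T_S$ and by all elements of $\mathcal A$ with entries in $\MM_w$.

Let $\mathcal B$ be the ring of those $a\in\KK(x,\ell)$ for which all $a_y$ lie in $\cO_w$. It is a semilocal principal ideal domain. Let $\pi$ generate its Jacobson radical, and put $\cR=\ZZ+\pi\mathcal B$. For $a\in\cR$ we have $\cT(a)=\frac12\Op(f)$, where $f(R)=a_{\FF_\ell R}$ for $R\ne0$ and $f(0)=\sum_ya_y$. The function $f$ is integral, equivariant for inertia, and constant modulo the maximal ideal, since $|\Omega|\equiv1\pmod\ell$. By Lemma \ref{lem:flat}(ii) it is regular. Thus $\cT(\cR)$ preserves $\Lambda_w$.

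Because $\ell$ is unramified in $\KK$, the sum $\sum_y\ord\pi_y$ is the number of orbits of inertia on $\Omega$. This is at most $3$, by Lemma \ref{lem:flat}(i). Writing $\alpha^n=(\pi a)/(\pi b)$ with $a,b\in\mathcal B$ coprime, we get from Lemma \ref{lem:den}
\[ h_w^+(\cT(\alpha^n))\le3\log\ell+\sum_y\log^+|\alpha_y^n|_w. \]
The sum in the statement is therefore at most $\log(2\ell^3)+(\ell+1)|n|h(\alpha)$.
\end{proof}

From now on we use the adelic structure $(\Lambda_w)$. The $T_R$ span the matrix algebra, so it satisfies the hypothesis of Lemma \ref{lem:ss}.

\subsection{An operator of small norm}
At an infinite place put $u_y=\alpha_y/|\alpha_y|$. Fix $\delta=2^{-17}$ and $L=4\delta^{-4}$.

\begin{lemma}\label{lem:small}
Eventually there are integers $1\le n_1,\dots,n_{16}\le L$ such that
\[ \wt X=\cT(1)\cT(u^{n_1})\cdots\cT(u^{n_{16}})\qquad\text{satisfies}\qquad\Av\bigl|\,\|\wt X\|_2^2-\delta\,\bigr|\le\delta^2 . \]
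\end{lemma}

\begin{proof}
Put $H_n=\diag(u^n)H\diag(u^{-n})$. By \eqref{eq:paley},
\begin{gather*}
\cT(u^n)\cT(u^n)^*=\tfrac12\cT(1)+\tfrac12\iota^*H_n\iota,\\
\Tr(H_nH_{n'})=\frac1\ell\sum_{y\ne z}\Bigl(\frac{u_y}{u_z}\Bigr)^{n-n'}=\frac1\ell\Bigl|\sum_yu_y^{n-n'}\Bigr|^2-\frac{\ell+1}{\ell}.
\end{gather*}
The numbers $\alpha_y/\alpha_z$, $y\ne z$, are conjugate to each other, have height $o(1)$, and take at least $\ell$ values. For $n\ne n'$, Bilu's theorem gives $\Av\Tr(H_nH_{n'})=o(\ell)$. This trace is at least $-2$, so also $\Av|\Tr(H_nH_{n'})|=o(\ell)$. For $n=n'$ the trace is $\ell+1$.

Let $B$ be a hermitian contraction on $\CC^\Omega$, depending on $w$. Applying Cauchy--Schwarz to $\Tr(B\sum_n\pm H_n)$ with suitable signs, we obtain
\[ \Av\sum_{n\le L}|\Tr(BH_n)|\le\Bigl((\ell+1)\sum_{n,n'\le L}\Av|\Tr(H_nH_{n'})|\Bigr)^{1/2}=\ell\bigl(\sqrt L+o(1)\bigr). \]
So $\Av|\Tr(BH_n)|\le\ell(L^{-1/2}+o(1))$ for some $n\le L$.

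Start from $\wt X_0=\cT(1)$, for which $\|\wt X_0\|_2^2=\frac12+o(1)$. Given $\wt X_{j-1}$, choose $n_j$ as above for $B=\iota\wt X_{j-1}^*\wt X_{j-1}\iota^*$, and put $\wt X_j=\wt X_{j-1}\cT(u^{n_j})$. Since $\wt X_{j-1}\cT(1)=\wt X_{j-1}$,
\[ \|\wt X_j\|_2^2=\frac12\|\wt X_{j-1}\|_2^2+\frac1{2\ell}\Tr(BH_{n_j}). \]
By induction $\Av\bigl|\|\wt X_j\|_2^2-2^{-j-1}\bigr|\le L^{-1/2}+o(1)$, and $L^{-1/2}=\delta^2/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:first}}
With these exponents, define matrices over $\MM$ by
\begin{gather*}
X=\cT(1)\cT(\alpha^{n_1})\cdots\cT(\alpha^{n_{16}}),\qquad X'=\cT(\alpha^{-n_{16}})\cdots\cT(\alpha^{-n_1})\cT(1),\\
Y_R=X'T_RX\qquad(R\in V).
\end{gather*}
By \eqref{eq:model}, they have the models $\wt X$, $\wt X^*$ and $\wt Y_R=\wt X^*T_R\wt X$, and $\Av h_w(Y_R)=o(\ell)$.

\emph{The rank of $Y_R$ is the same for all $R\ne0$.} As $\SL_2(\FF_\ell)$ is perfect, each of its elements $g$ is the image of some $\sigma\in G_{\KK(\zeta)}$. Since $g$ preserves $\psi$, the linear map $\phi:T_R\mapsto T_{gR}$ is an automorphism of the matrix algebra, and so it preserves ranks. It sends $\Pi_y$ to $\Pi_{gy}$. Acting on entries, $\sigma$ also preserves ranks; it fixes the $T_R$ and sends $\alpha_y$ to $\alpha_{gy}$. Hence $\phi\circ\sigma$ fixes every $\cT(\alpha^n)$ and maps $Y_R$ to $Y_{gR}$. This proves the claim. We write the common rank as $r=\eta\ell$.

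\emph{Two moment identities.} Fix $w\mid\infty$. Put $A=\wt X\wt X^*=\sum_Sa_ST_S$ and $\delta_w=\|\wt X\|_2^2$. Then $a_0=\delta_w$, $a_{-S}=\overline{a_S}$, and $\sum_S|a_S|^2=\tr A^2\le\delta_w$. With
\[ A_R=T_RAT_R^{-1}=\sum_Sa_S\,\psi(R,S)^2\,T_S, \]
we have $\|\wt Y_R\|_2^2=\tr(AA_R)$ and $\|\wt Y_R\|_4^4=\tr(AA_RAA_R)$. Orthogonality of characters gives
\begin{equation}\label{eq:moments}
\frac1{\ell^2}\sum_R\|\wt Y_R\|_2^2=\delta_w^2,\qquad
\frac1{\ell^2}\sum_R\|\wt Y_R\|_4^4=\sum_S|a_S|^2\,\|\wt Y_S\|_2^2 .
\end{equation}

\emph{An upper bound for the rank.} At a finite place $T_R$ is an isometry and $2\Lambda_w\subseteq\Lambda_w^+\subseteq\Lambda_w$. Therefore
\[ \log\|{\wedge^r}Y_R\|_w\le h_w^+(X')+h_w^+(X)-2r\log|2|_w. \]
By Lemma \ref{lem:int}, Proposition \ref{prop:rank} applies to $Y_R$ with $\kappa=4$. Averaging over $R\ne0$, and using \eqref{eq:moments} and Lemma \ref{lem:small}, we find
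\begin{equation}\label{eq:upper}
\eta\le16\Av\delta_w^2+o(1)\le48\delta^2+o(1).
\end{equation}

\emph{A lower bound for the rank.} By Lemma \ref{lem:small}, we have $\delta/2\le\delta_w\le2\delta$ outside a set of infinite places of weight at most $2\delta$. Choose one such place at which also $X\approx_{o(1)}\wt X$ and $X'\approx_{o(1)}\wt X^*$. There, \eqref{eq:tail} gives, uniformly for $R\ne0$,
\[ \|\wt Y_R\|_2^2\le\eta+o(1),\qquad\|\wt Y_R\|_2^4\le\eta\,\|\wt Y_R\|_4^4+o(1). \]
Moreover $\|\wt Y_0\|_2^2\le\delta_w$. By Cauchy--Schwarz and \eqref{eq:moments},
\[ \delta_w^4\le\frac1{\ell^2}\sum_R\|\wt Y_R\|_2^4\le\eta\sum_S|a_S|^2\|\wt Y_S\|_2^2+o(1)\le\eta\,(\delta_w^3+\delta_w\eta)+o(1). \]
Inserting \eqref{eq:upper} and passing to the limit, we get
\[ \delta^4/16\le48\delta^2(8\delta^3+96\delta^3), \]
that is, $1/\delta\le79872$. This contradicts $1/\delta=2^{17}$.\qed

\section{Application to Galois representations}

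\subsection{The upper layers}
Let $\rho:G_\KK\to\GL_2(\ZZ_\ell)$ be continuous, $x\in\PP^1(\ZZ_\ell)$ and $q=\ell^k$. Let $\KK_q$ be the field generated by $\mu_q$ and the field cut out by $\rho$ modulo $q$. For $n\ge k$ put
\[ \MM_0=\KK_q(x,\ell^{n-k}),\qquad\MM=\KK_q(x,\ell^n). \]

\begin{lemma}\label{lem:upper}
Suppose that $\rho(G_{\KK(\mu_q)})\supseteq\Gamma(\ell^s)$, that some unit $t\equiv1\pmod{\ell^s}$ satisfies $t^2\not\equiv1\pmod q$, and that $n-k\ge\max\{k,s\}$. Then $\MM/\MM_0$ is cyclic of degree $q$, and
\[ h(\alpha)\ge c_1-\Delta(\MM/\MM_0)\qquad\text{for all }\alpha\in\KK(x,\ell^n)\setminus\KK(x,\ell^{n-1}). \]
\end{lemma}

\begin{proof}
Choose a basis in which $x$ has affine coordinate $z=0$. An element of $G_{\MM_0}$ acts by $z\mapsto(az+b)/(a'z+b')$, where the matrix is trivial modulo $q$ and $\ell^{n-k}\mid b$. On $\ell^{n-k}\ZZ/\ell^n\ZZ$ this is the translation by $b$. So $\MM/\MM_0$ is cyclic. By hypothesis some $\tau\in G_{\MM_0}$ acts by $z\mapsto z+\ell^{n-k}$, so the degree is $q$ and $\tau$ is a generator.

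If the inequality fails, Proposition \ref{prop:kummer} gives $\tau\alpha=\zeta\alpha$ with $\zeta\in\mu_q$. The conjugates of $\alpha$ over $\KK(x,\ell^{n-1})$ are its images under the powers of $\tau^{q/\ell}$. They are not all equal, so $\zeta$ has order $q$. Let $\sigma\in G_{\KK(\mu_q)}$ act by $\diag(t,t^{-1})$. It fixes $\alpha$ and $\zeta$, and $\sigma\tau\sigma^{-1}$ acts by $z\mapsto z+t^2\ell^{n-k}$. Hence $\zeta\alpha=\sigma\tau\sigma^{-1}\alpha=\zeta^{t^2}\alpha$, against the choice of $t$.
\end{proof}

From now on $c=\min\{c_1/2,\,c_2\}$.

\begin{theorem}\label{thm:prime}
There is an absolute constant $\ell_0$ such that, if $\ell\ge\ell_0$, $\rho$ satisfies \textup{(BT)} and $\rho(G_\KK)\supseteq\SL_2(\ZZ_\ell)$, then $h(\alpha)\ge c$ for every $\alpha\in\KK(x,\ell^n)\setminus\KK$.
\end{theorem}

\begin{proof}
Take $n$ minimal. For $n=1$ use Theorem \ref{thm:first}. For $n\ge2$ and $\ell\ge5$ the group $\SL_2(\ZZ_\ell)$ is perfect, so Lemma \ref{lem:upper} applies with $k=1$, $s=0$, $t=2$. It remains to bound the defect.

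Let $w\mid\ell$. Up to an unramified extension, $\MM_{0,w}$ is contained in the field of points of a finite flat group scheme killed by $\ell^{n-1}$. Fontaine's bound \cite[Th\'eor\`eme A and its corollary]{Fo} gives $\fd(\MM_{0,w}/\QQ_\ell)<n-1+\frac1{\ell-1}$. If inertia at $w$ moves $x$ modulo $\ell$, then $\fd(\MM_w/\QQ_\ell)\ge n-\frac1{\ell-1}$ by Lemma \ref{lem:diff}. Since $e_w\ge\ell-1$, we get $\Delta_w\le\frac3{\ell-1}$ at these places. Inertia fixes at most two of the $\ell+1$ lines, and $G_\KK$ permutes the lines transitively. So the remaining places have total weight at most $\frac2{\ell+1}$, and there $\Delta_w\le2$. Thus $\Delta(\MM/\MM_0)\le\frac{7\log\ell}{\ell-1}$, which is at most $c_1/2$ for large $\ell$.
\end{proof}

\subsection{Adelic lines}
Let $\cP$ be a set of primes, and let $\rho=(\rho_\ell):G_\KK\to\prod_{\ell\in\cP}\GL_2(\ZZ_\ell)$ be continuous. Write $\rho^{(\ell)}$ for the product of the $\rho_{\ell'}$ with $\ell'\ne\ell$. For $x\in\prod_{\ell\in\cP}\PP^1(\ZZ_\ell)$ and an integer $N$ with prime factors in $\cP$, let $\KK(x,N)$ be the field fixed by the stabilizer of $x$ modulo $N$.

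\begin{theorem}\label{thm:main}
Assume that:
\begin{itemize}
\item[(i)] the image of $\rho$ contains an open subgroup of $\prod_{\ell\in\cP}\SL_2(\ZZ_\ell)$;
\item[(ii)] for almost all $\ell\in\cP$, $\rho_\ell$ satisfies \textup{(BT)} and $\rho^{(\ell)}$ is unramified above $\ell$;
\item[(iii)] at every place above a prime $\ell\in\cP$, inertia has infinite projective image under $\rho_\ell$, and wild inertia has finite image under $\rho^{(\ell)}$.
\end{itemize}
Then $\bigcup_{x,N}\KK(x,N)$ contains only finitely many elements of height less than $c$. In particular, it has property \textup{(B)}.
\end{theorem}

\begin{proof}
Taking commutators in (i), we see that $\rho(G_{\KK^{\rm ab}})$ contains a product $\prod_\ell\Gamma(\ell^{s_\ell})$ with almost all $s_\ell=0$. Let $\Sigma$ be the finite set of $\ell\in\cP$ for which $\ell<\ell_0$, or $s_\ell>0$, or a condition in (ii) fails.

Let $\alpha\in\KK(x,N)$ have height less than $c$, with $N$ minimal. Let $\ell^n$ divide $N$ exactly, with $n\ge1$, and put $\KK'=\KK(x,N/\ell^n)$. Then $\alpha$ lies in $\KK'(x_\ell,\ell^n)$ but not in $\KK'(x_\ell,\ell^{n-1})$, and $\rho_\ell(G_{\KK'\KK^{\rm ab}})\supseteq\Gamma(\ell^{s_\ell})$.

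If $\ell\notin\Sigma$, then $\ell$ is unramified in $\KK'$, and Theorem \ref{thm:prime} over $\KK'$ gives a contradiction. So $\ell\in\Sigma$. Fix $q=\ell^k$, depending only on $\ell$ and $s_\ell$, for which a unit $t$ as in Lemma \ref{lem:upper} exists. The field $\KK'_q$ lies in the compositum $\LL$ of $\KK_q$ and the field cut out by $\rho^{(\ell)}$. By (iii), Lemma \ref{lem:sen} applies to $\LL$. Hence the defect of $\KK'_q(x_\ell,\ell^n)/\KK'_q(x_\ell,\ell^{n-k})$ is at most $c_1/2$ once $n$ exceeds a bound independent of $x$ and $N$. Lemma \ref{lem:upper} over $\KK'$ now bounds $n$.

Thus $N$ is bounded, and $\alpha$ lies in one of finitely many number fields. Northcott's theorem concludes the proof.
\end{proof}

\section{Geometric and modular examples}

\begin{corollary}\label{cor:ell}
Let $E$ be an elliptic curve without complex multiplication over a number field $\KK$. Only finitely many numbers of height less than $c$ lie in the field of definition of a cyclic subgroup of $E$.
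\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to the adelic Tate module; the fields $\KK(x,N)$ are exactly the fields $\KK(C)$. Condition (i) is Serre's open image theorem \cite{Se72}. Condition (ii) holds at the primes that are unramified in $\KK$ and of good reduction. For (iii), the Hodge--Tate weights $0,1$ are distinct, so inertia has infinite projective image. After a finite extension $E$ is semistable, and wild inertia then acts trivially on the torsion prime to $\ell$.
\end{proof}

Every curve isogenous to $E$ is isomorphic to $E/C$ with $C$ cyclic, and $j(E/C)\in\KK(C)$. This completes the proof of Theorem \ref{A}. If $E$ has complex multiplication, the fields $\KK(C)$ lie in an abelian extension of a number field. By \cite{AZ}, their union therefore has (B) for \emph{every} elliptic curve over a number field.

\begin{corollary}\label{cor:mod}
Let $f$ be a newform of weight two without complex multiplication, of any level and character. Let $\cP$ be the set of primes $\ell$ above which its Hecke field has a place $\lambda$ with completion $\QQ_\ell$. For each $\ell\in\cP$ choose one such $\lambda$ and a stable lattice in $\rho_{f,\lambda}$. Then the conclusion of Theorem \ref{thm:main} holds for the family $(\rho_{f,\lambda})_{\ell\in\cP}$.
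\end{corollary}

\begin{proof}
The fields of lines do not change under duality. So we may realize $\rho_{f,\lambda}$ as a summand, with Hodge--Tate weights $0,1$, of the rational Tate module of the abelian variety attached to $f$. Conditions (ii) and (iii) follow as before. Condition (i) follows from the adelic form \cite[Theorem 2.3.1]{Lo} of the open image theorem of Momose and Ribet.
\end{proof}

\appendix
\section{Local computations}

\subsection{One-dimensional $\ell$-divisible groups}
Let $\ell\ge5$, $W=W(\overline\FF_\ell)$ and $K=W[1/\ell]$. Let $\cG$ be an $\ell$-divisible group over $W$ of height two and dimension one. Put $\cV=\cG[\ell]$ and $V=\cV(\overline K)$. There are two standard cases.

In the \emph{supersingular} case $\cG$ is a formal group with a parameter $z$, and $[\ell^n](z)/[\ell^{n-1}](z)$ is a unit times an Eisenstein polynomial of degree $\ell^{2n}-\ell^{2n-2}$.

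In the \emph{ordinary} case $\cG$ is an extension of $\QQ_\ell/\ZZ_\ell$ by $\mu_{\ell^\infty}$, with a Serre--Tate parameter $\xi\in1+\ell W$. The fibre of $\cG[\ell^n]$ above $1/\ell^n$ is given by $y^{\ell^n}=\xi$. Its points correspond to the cyclic subgroups of order $\ell^n$ that meet $\mu_\ell$ trivially. Either $\ord(\xi-1)=1$, and the equation is Eisenstein in $y-1$; or $\xi=\xi_1^\ell$ with $\xi_1\in1+\ell W$, and $\cV\cong\mu_\ell\times\ZZ/\ell$.

\begin{lemma}\label{lem:flat}
\begin{itemize}
\item[(i)] $G_K$ has at most three orbits, and at most two fixed points, on the lines of $V$.
\item[(ii)] An integral $G_K$-equivariant function on $V$ that is constant modulo the maximal ideal belongs to $\cO(\cV)$.
\item[(iii)] For $f\in\cO(\cV)$ one has $\sum_{R\in V}f(R)\in\ell W$.
\end{itemize}
\end{lemma}

\begin{proof}
In the three situations above, the orbits have sizes $(\ell+1)$, $(1,\ell)$ and $(1,1,\ell-1)$. This gives (i). Each connected component of $\cV$ has coordinate ring $W[z]/(g)$ or $W[z]/(zg)$, with $g$ Eisenstein. The first ring is a maximal order. The second consists of the pairs in $W\times W[z]/(g)$ with equal residues. This gives (ii). These rings are local, of rank divisible by $\ell$, with residue field $\overline\FF_\ell$. So their trace maps vanish modulo $\ell$, which gives (iii).
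\end{proof}

\begin{lemma}\label{lem:diff}
Let $C\subset\cG(\overline K)$ be cyclic of order $\ell^n$. If $C[\ell]$ is not $G_K$-stable, then $\fd(K(C)/K)\ge n-\frac1{\ell-1}$.
\end{lemma}

\begin{proof}
In the ordinary case $K(C)=K(y)$. The minimal polynomial of $y$ is $y^{\ell^n}-\xi$ or $(y^{\ell^n}-\xi)/(y^{\ell^{n-1}}-\xi_1)$, since in the respective cases these are Eisenstein in $y-1$. Their derivatives at $y$ have valuations $n$ and $n-\frac1{\ell-1}$.

In the supersingular case let $P$ generate $C$, so that $z(P)$ is a uniformizer of $K(P)$. As $[\ell^n]'(z)$ is $\ell^n$ times a unit, $\fd(K(P)/K)=n-\frac1{\ell^2-1}$. The conjugates of $P$ over $K(C)$ lie in $C$, and $\ord(z(P')-z(P))=\ord z(P'-P)$. Hence
\[ \fd(K(P)/K(C))\le\sum_{0\ne Q\in C}\ord z(Q)\le\sum_{j\ge1}\frac{\ell^j-\ell^{j-1}}{\ell^{2j}-\ell^{2j-2}}=\frac\ell{\ell^2-1}, \]
and we conclude by subtraction.
\end{proof}

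\subsection{A consequence of Sen's theorem}
Now $\ell$ is any prime. For fixed $k$ we use formula \eqref{eq:defect} whether or not the extension is cyclic.

\begin{lemma}\label{lem:sen}
Suppose that the image of $\rho:G_\KK\to\GL_2(\ZZ_\ell)$ contains an open subgroup of $\SL_2(\ZZ_\ell)$, and that inertia has infinite projective image at every place above $\ell$. Let $\LL/\KK$ be Galois, with finite wild inertia groups above $\ell$. Then
\[ \Delta\bigl(\BB(x,\ell^n)/\BB(x,\ell^{n-k})\bigr)\longrightarrow0\qquad(n\to\infty), \]
uniformly in $x\in\PP^1(\ZZ_\ell)$ and in the finite subextensions $\BB/\KK$ of $\LL$.
\end{lemma}

\begin{proof}
There are finitely many Galois orbits on $\PP^1(\ZZ_\ell)$, so we may fix $x$. The sum in \eqref{eq:defect} is an integral over the embeddings $\overline\QQ\to\overline\QQ_\ell$, for the invariant probability measure, and $\Delta_w\le k+1$. By dominated convergence, it suffices to show that $\sup_\BB\Delta_w\to0$ for almost every embedding. Fix a place $v\mid\ell$ of $\KK$ and a decomposition group. Varying the embedding above $v$ replaces $x$ by a random conjugate $y$, whose distribution has no atoms.

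The projective image $G$ of inertia is an infinite $\ell$-adic Lie group. So it contains the class of $g=\exp Z$ for some non-scalar $Z\equiv0\pmod{\ell^2}$. We may assume that $y$ is not one of the at most two eigenlines of $Z$. Then there is $j$ such that $g^a$ fixes $y$ modulo $\ell^n$ exactly when $\ord a\ge n-j$.

Let $F_n/\KK_v$ be the field of definition of $y_n=y\bmod\ell^n$, and let $e_n$ and $e$ be the absolute ramification indices of $F_n$ and $\KK_v$. Then $e_n\ge\ell^{n-j}$. By Sen's theorem \cite{Sen} (see also \cite[Appendix A]{CT}), $g^{\ell^m}$ lies in the upper ramification group $G^u$ for $0\le u\le em-O(1)$. Thus $|G^uy_n|\ge\ell^{n-u/e-O(1)}$. The formula for the different in \cite[Lemma 2.1]{CG} gives
\[ \fd(F_n/\KK_v)=\frac1e\int_{-1}^\infty\Bigl(1-\frac1{|G^uy_n|}\Bigr)du\ge n-O(1). \]

Let $B$ be the completion of $\BB$. It lies in a tame extension of a fixed finite extension of $\KK_v$, so $\fd(BF_1/\KK_v)$ is bounded independently of $B$. For $m\ge2$ put
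\[ \eps_m(B)=1+\frac1{e_{m-1}}-\fd(BF_m/BF_{m-1}). \]
Since $[F_m:F_{m-1}]\le\ell$, the standard upper bound for the different \cite[Ch.~III, \S6]{Se68} shows that $\eps_m(B)\ge0$. The estimates above show that $\sum_m\eps_m(B)$ is bounded independently of $B$. A relative different can only decrease under base change, so $\eps_m(B)$ increases with $B$. As the fields $B$ form a directed set, $\sum_m\sup_B\eps_m(B)$ converges, and its terms tend to $0$. Finally,
\[ \Delta_w\le\frac1{e_{n-k}}+\sum_{m=n-k+1}^n\eps_m(B), \]
which proves the lemma.
\end{proof}

\end{document}
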